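\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{subc}[theorem]{Subclaim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gi}{\mathfrak i}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gs}{\mathfrak s}
\newcommand{\gu}{\mathfrak u}
\newcommand{\gK}{\mathfrak K}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cD}{\mathscr D}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
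\newcommand{\cN}{\mathscr N}
\newcommand{\cP}{\mathscr P}
\newcommand{\cY}{\mathscr Y}
\newcommand{\bbB}{\mathbb B}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bV}{\mathbf V}
\newcommand{\bq}{\mathbf q}
\newcommand{\bj}{\mathbf j}
\newcommand{\Ms}{\operatorname{Ms}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Rang}{\operatorname{Rang}}
\newcommand{\LOC}{\mathrm{LOC}}

\begin{document}

\title{What is the price of $\gp=\gd<\ga$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a measurable cardinal below $\mu$, Shelah forced
$\gu=\gb=\gd=\mu<\ga$, and he remarked that $\gp=\mu$ can be added. We find
the exact hypothesis for this result. A c.c.c.\ $\sigma$-ideal on a cardinal
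below $\mu$ suffices to force
$\gp=\add(\cN)=\gu=\cof(\cN)=\mu<\ga$ by a c.c.c.\ forcing. When
$2^{<\mu}=\mu$, such an ideal is also necessary, already for
$\gp=\gd=\mu<\ga$. Moreover, $\gp=\gd<\ga$ is equiconsistent with a
measurable cardinal.

The main step is a ZFC criterion which, under $\gp=\gd$, tells exactly when
$\gd<\ga$. It shows that $\gp=\gd=\aleph_n$ implies $\ga=\aleph_n$, where the
case $n=1$ is the recent solution of Roitman's problem. It also shows that
$\gp=\gi$ implies $\ga=\gi$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\medskip

\noindent\S0\quad Introduction
\medskip

\noindent\S1\quad On measuring few functions
\begin{quote}
[We define $\Ms(\nu,\theta)$, a fragment of measurability, and record its
effect on MAD families and on independent families.]
\end{quote}

\noindent\S2\quad On $\gp=\gd$ in ZFC
\begin{quote}
[If $\gp=\gd=\mu$ and $\Ms(\nu,\mu)$ fails for all $\nu<\mu$, we build a MAD
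family of size $\mu$.]
\end{quote}

\noindent\S3\quad Recovering the measurable
\begin{quote}
[From $\gp=\gd<\ga$ we get an inner model with a measurable cardinal. For
c.c.c.\ extensions we get a saturated ideal in the ground model.]
\end{quote}

\noindent\S4\quad On $\mathrm{CON}(\gp=\gu=\gd<\ga)$
\begin{quote}
[We force from the hypothesis which \S3 shows to be necessary. Of the earlier
sections only \S1 is used.]
\end{quote}

\section{Introduction}

We are concerned with the assumptions needed for making the almost
disjointness number $\ga$ larger than the dominating number $\gd$.

Shelah \cite{Sh04}, \cite{Sh21} gave two kinds of models of
$\gb=\gd=\mu<\ga$. The first kind needs no large cardinal and allows
$\mu=\aleph_2$. Fischer and Mej\'ia \cite{FM17}, continuing \cite{Me15}, showed
that in such models $\gp=\gs$ can be any uncountable regular cardinal, but it
stays below $\gb$. The second kind \cite[Theorem 4.1]{Sh21} starts from a
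measurable $\kappa<\mu$ and has also $\gs=\gu=\mu$. The discussion closing
\cite[\S4]{Sh21} states, without a detailed proof, that $\gp=\mu$ can be
added. The opening of that section points to further work on removing the
measurable.

We show that with $\gp=\mu$ the large cardinal cannot be removed, and we
replace Shelah's hypothesis by the optimal one. Call an uncountable cardinal
$\kappa$ \emph{quasi-measurable} if there is a proper $\kappa$-complete ideal
$I$ on $\kappa$, containing the singletons, such that $\cP(\kappa)/I$ is
c.c.c. Measurable and real-valued measurable cardinals are examples. By
theorems of Ulam and Tarski, under CH the quasi-measurable cardinals are just
the measurable ones \cite[Chapter 10]{Je03}.

\begin{theorem}\label{A}
Let $\mu<\lambda$ be uncountable regular cardinals with $2^{<\mu}=\mu$ and
$\lambda^{<\mu}=\lambda$. The following are equivalent:
\begin{enumerate}
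\item[(A)] there is a quasi-measurable cardinal below $\mu$;
\item[(B)] some c.c.c.\ forcing forces
$\gp=\add(\cN)=\gu=\cof(\cN)=\mu$ and $\ga=\gi=\gc=\lambda$;
\item[(C)] some c.c.c.\ forcing forces $\gp=\gd=\mu<\ga$.
\end{enumerate}
The implication from {\rm(A)} to {\rm(B)} does not need $2^{<\mu}=\mu$.
\end{theorem}

No other method can do with less:

\begin{theorem}\label{B}
If $\gp=\gd<\ga$, then there is an inner model with a measurable cardinal. So
$\mathrm{ZFC}+\gp=\gd<\ga$ is equiconsistent with $\mathrm{ZFC}+{}$``there is
a measurable cardinal''.
\end{theorem}

Both rest on a theorem of ZFC. Write $\Ms(\nu,\theta)$ when any $\theta$
functions from $\nu$ to $\omega$ are constant modulo a single non-principal
ultrafilter on $\nu$.

\begin{theorem}\label{C}
Assume $\gp=\gd=\mu$. Then $\ga>\mu$ if and only if $\Ms(\nu,\mu)$ holds for
some $\nu<\mu$.
\end{theorem}

\begin{conclusion}\label{D}
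1) If $\gp=\gd$ and no cardinal below $\gd$ is weakly inaccessible, then
$\ga=\gd$.

\noindent
2) If $\gp=\gi$, then $\ga=\gi$.
\end{conclusion}

The closest earlier result is the theorem of Pelayo-G\'omez \cite{PG26} that
$\gd=\aleph_1$ implies $\ga=\aleph_1$, which solved Roitman's problem. It gives
both parts of \ref{D} when $\gd=\aleph_1$. In \ref{C} we cannot replace $\gp$
by $\gb$, because of Shelah's model of $\gb=\gd=\aleph_2<\ga$. We cannot
replace $\gd$ by $\gb$ or $\gu$, because $\gu=\aleph_1<\ga$ is consistent
\cite{GK21}.

\medskip
\centerline{$*\qquad*\qquad*$}
\medskip

Here is the idea for the hard direction of \ref{C}. From \cite{PG26} we take
the following device. For each interval partition from a dominating sequence,
one keeps a decreasing sequence of sets of \emph{reserved} intervals, which
later members of the family must avoid. A new member supported on reserved
intervals then has to be made almost disjoint only from the members built
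before the reservation began. In \cite{PG26} there are countably many of
those, so the ideal of sets almost disjoint from them is generated by $\gd$
sets.

We have to face uncountably many members, and two further steps take the place
of countability. First, we transfer functions on the almost disjoint family to
functions on natural numbers. A set on which all the transferred functions are
bounded would yield an ultrafilter as in $\Ms$. This gives $\mu$ sets which
need not generate the ideal, but do meet each sufficiently dense set in it.
Second, at stages of countable cofinality we merge these sets, and so pass
from ``meets infinitely often'' to ``meets in almost every reserved
interval''.

The forcing in \S4 follows Shelah's plan of a long chain of short iterations
\cite[\S4]{Sh21}; see also \cite{Br07}. We use generic ultrapowers in place of
ultrapowers, and we supply the steps which take care of $\gp$ and of the null
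ideal.

We do not settle the following.

\begin{problem}
1) Does the consistency of ZFC alone give that of $\gs=\gd<\ga$, or of
$\gu=\gd<\ga$?

\noindent
2) (Vaughan \cite{Va90}) Is $\gi<\ga$ consistent?
\end{problem}

By \ref{B}, a positive answer to (1) has to come from models with $\gp<\gd$.
By \ref{D}(2), a model for (2) has to satisfy $\gp<\gi$.

\begin{notation}
1) For the cardinal invariants see \cite{Bl10}; $\cN$ is the null ideal. We use
freely that $\gb$ is regular, $\gp\le\gb\le\ga,\gu$, $\gs\le\gd\le\gi$, and
$\add(\cN)\le\gb\le\gd\le\cof(\cN)$.

\noindent
2) ``Almost all'' means all but finitely many. For $\cB\subseteq\cP(\omega)$,
let $\cB^\perp$ be the family of subsets of $\omega$ having finite
intersection with every member of $\cB$.

\noindent
3) An \emph{interval partition} $\bar I=\langle I_j:j<\omega\rangle$ divides
$\omega$ into consecutive non-empty finite intervals. Put
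$I[R]=\bigcup_{j\in R}I_j$. A set is \emph{$\bar I$-large} if it meets $I_j$
for almost all $j$.

\noindent
4) Forcing notions are preorders with a weakest element.
$\bbP\lessdot\bbP'$ means that $\bbP$ is a complete subforcing of $\bbP'$, and
FS stands for finite support.
\end{notation}

\section{On measuring few functions}

\begin{definition}\label{ms}
1) A family $F$ of functions from an infinite set $X$ to $\omega$ is
\emph{measurable} if for some non-principal ultrafilter $D$ on $X$, each
$f\in F$ is constant on a member of $D$. Equivalently, there are $n_f<\omega$
for $f\in F$ such that any finitely many of the sets $f^{-1}\{n_f\}$ have
infinite intersection.

\noindent
2) For infinite cardinals $\nu,\theta$, let $\Ms(\nu,\theta)$ say that every
$F\subseteq{}^\nu\omega$ of size at most $\theta$ is measurable.
\end{definition}

\begin{remark}
In topological form, as a question on closed discrete subsets of powers of
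$\omega$, this property goes back to Mycielski \cite{My64} and Mr\'owka
\cite{Mr66}. Claim \ref{avg} is the combinatorial content of Shelah's
ultrapower argument, and \ref{least} is Ulam's argument.
\end{remark}

\begin{claim}\label{avg}
Assume $\nu\le\theta$ and $\Ms(\nu,\theta)$. Then there is no MAD family of
size $\theta$, and no maximal independent family of size $\theta$.
\end{claim}

\begin{proof}
Let $\cA$ be an almost disjoint or an independent family of size $\theta$. Fix
distinct $a_\eta\in\cA$ for $\eta<\nu$. For $k<\omega$ let $f_k(\eta)$ be $1$
if $k\in a_\eta$, and $0$ otherwise. In each case below we add at most $\theta$
further functions, take values $n_f$ as in \ref{ms}(1), and put
$a=\{k:n_{f_k}=1\}$.
\smallskip

\noindent\underline{Case 1}: $\cA$ is almost disjoint.

For $m<\omega$ add $g_m(\eta)=\min(a_\eta\setminus m)$. For $b\in\cA$ add a
function $h_b$ such that $a_\eta\cap b\subseteq h_b(\eta)$ whenever
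$a_\eta\ne b$.

Let $k=n_{g_m}$. Some $\eta$ has $g_m(\eta)=k$ and $f_k(\eta)=n_{f_k}$, so
$k\in a\setminus m$. Thus $a$ is infinite. If $k\in a\cap b$, some $\eta$ with
$a_\eta\ne b$ has $f_k(\eta)=1$ and $h_b(\eta)=n_{h_b}$, so $k<n_{h_b}$. Thus
$a\in\cA^\perp$, and $\cA$ is not maximal.
\smallskip

\noindent\underline{Case 2}: $\cA$ is independent.

Let $b$ be an intersection of finitely many distinct members of $\cA$, each
possibly replaced by its complement. Let $m<\omega$ and $e<2$. For almost all
$\eta$ there is $k\in b\setminus m$ with $f_k(\eta)=e$. Add a function
$g_{b,m,e}$ which picks such a $k$ whenever there is one.

Let $k=n_{g_{b,m,e}}$. Infinitely many $\eta$ have $g_{b,m,e}(\eta)=k$ and
$f_k(\eta)=n_{f_k}$, so $k\in b\setminus m$ and $n_{f_k}=e$. Hence $a$ splits
every such $b$, and $\cA$ is not maximal.
\end{proof}

\begin{claim}\label{least}
Assume that $\nu$ is the least infinite cardinal with $\Ms(\nu,\mu)$, and that
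$\nu\le\mu$. Then
\begin{enumerate}
\item[(a)] if $\cH$ is a family of at most $\mu$ functions with domain $\nu$,
each with range of size $<\nu$, then all members of $\cH$ are constant modulo
a single non-principal ultrafilter on $\nu$;
\item[(b)] $\nu$ is weakly inaccessible.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Functions with finite range are constant modulo any ultrafilter. For each
other $g\in\cH$, choose a non-measurable family $F_g$ of at most $\mu$
functions on $\Rang(g)$. Let $D$ witness that all the functions $f\circ g$,
with $f\in F_g$, form a measurable family. Every member of $F_g$ is constant
modulo the image of $D$ under $g$. So this image is principal, that is, $g$ is
constant modulo $D$.

(b) The identity function on $\omega$ shows that $\nu>\omega$. Put into $\cH$
the functions $\eta\mapsto\min\{\eta,\beta\}$ for $\beta<\nu$. Then an
ultrafilter $D$ as in (a) contains all final segments of $\nu$.

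Suppose $\nu$ is singular. Add to $\cH$ a non-decreasing unbounded function
from $\nu$ to $\cf(\nu)$. Its fibres are bounded, so it is not constant modulo
$D$, a contradiction.

Suppose $\nu=\rho^+$. Fix injections $e_\eta:\eta\to\rho$ for $\eta<\nu$. For
$\beta<\nu$ add to $\cH$ a function $g_\beta:\nu\to\rho$ with
$g_\beta(\eta)=e_\eta(\beta)$ for $\eta>\beta$. Any two of these functions
differ everywhere on a final segment. So their constant values modulo $D$ are
$\nu$ distinct elements of $\rho$, a contradiction.
\end{proof}

\section{On $\gp=\gd$ in ZFC}

We begin with a way of meeting fewer than $\gp$ demands on a colouring, at the
cost of discarding intervals.

\begin{claim}\label{colour}
Assume
\begin{enumerate}
\item[(a)] $\bar I$ is an interval partition and $R\subseteq\omega$ is
infinite;
\item[(b)] $\nu<\gp$, and $x_i,N_i\subseteq\omega$ for $i<\nu$;
\item[(c)] for every finite $u\subseteq\nu$ and almost all $k$, some
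$n<\omega$ lies in $N_i$ for all $i\in u$ with $k\in x_i$.
\end{enumerate}
Then there are an infinite $R'\subseteq R$ and $c:I[R']\to\omega$ such that,
for each $i<\nu$, we have $c(k)\in N_i$ for almost all $k\in x_i\cap I[R']$.
\end{claim}

\begin{proof}
Let $T$ be the countable set of pairs $(j,\sigma)$ with $j\in R$ and
$\sigma:I_j\to\omega$. For $i<\nu$ and $m<\omega$ put
\[
T_i=\{(j,\sigma)\in T:\sigma[x_i\cap I_j]\subseteq N_i\},\qquad
T^m=\{(j,\sigma)\in T:j\ge m\}.
\]
By (c), any finitely many of these sets have infinite intersection. So some
infinite $T'\subseteq T$ is almost contained in each of them. Because of the
sets $T^m$, the set $R'$ of first coordinates of members of $T'$ is infinite.
For $j\in R'$ pick $\sigma_j$ with $(j,\sigma_j)\in T'$, and let
$c=\bigcup_{j\in R'}\sigma_j$.
\end{proof}

Until the end of the proof of \ref{mad} assume $\gp=\gd=\mu$. Then $\gb=\mu$,
so $\mu$ is regular. Fix $\cD\subseteq{}^\omega\omega$ of size $\mu$ such that
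every member of ${}^\omega\omega$ is below some member of $\cD$ at every
coordinate.

\begin{claim}\label{catch}
Let $\cB$ be an infinite almost disjoint family of size $<\mu$ such that
$\Ms(|\cB|,\mu)$ fails, and let $\bar I$ be an interval partition. Then there
is a non-empty $\cG\subseteq\cB^\perp$ of size at most $\mu$ such that every
$\bar I$-large $y\in\cB^\perp$ has infinite intersection with some member of
$\cG$.
\end{claim}

\begin{proof}
Let $\{f_\eta:\eta<\mu\}$ be a non-measurable family of functions from $\cB$ to
$\omega$. By induction on $\eta<\mu$ choose an infinite $R_\eta$ and
$c_\eta:I[R_\eta]\to\omega$ such that $R_\eta\subseteq^*R_{\eta'}$ for
$\eta'<\eta$ and
\begin{enumerate}
\item[$(*)$] for each $a\in\cB$, we have $c_\eta(k)=f_\eta(a)$ for almost all
$k\in a\cap I[R_\eta]$.
\end{enumerate}
[Why can we? As $\eta<\gp$, the earlier sets have an infinite
pseudo-intersection $R$. Apply \ref{colour} to $R$ and the pairs
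$(a,\{f_\eta(a)\})$ for $a\in\cB$. Clause (c) there holds because $\cB$ is
almost disjoint.]

Let $\cG$ consist of the following sets.
\begin{enumerate}
\item[(i)] For $\eta<\mu$ and $d\in\cD$, the set
$\{k\in I[R_\eta]:k\le d(c_\eta(k))\}$.
\item[(ii)] For each finite non-empty $u\subseteq\mu$ and
$\langle n_\eta:\eta\in u\rangle\in{}^u\omega$ such that
\[
s=\{a\in\cB:f_\eta(a)=n_\eta\text{ for all }\eta\in u\}
\]
is finite, the set
$\bigcap_{\eta\in u}c_\eta^{-1}\{n_\eta\}\setminus\bigcup s$.
\end{enumerate}
Let $a\in\cB$. By $(*)$, almost all elements of $a$ lying in a set of type (i)
are at most $d(f_\eta(a))$. A set of type (ii) is disjoint from $a$ if
$a\in s$. If $a\notin s$, then $f_\eta(a)\ne n_\eta$ for some $\eta\in u$, so
by $(*)$ the set has finite intersection with $a$. Hence
$\cG\subseteq\cB^\perp$.

Now let $y\in\cB^\perp$ be $\bar I$-large.
\smallskip

\noindent\underline{Case 1}: some $c_\eta$ takes infinitely many values on
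$y\cap I[R_\eta]$.

For each such value $n$ pick $k_n\in y$ with $c_\eta(k_n)=n$. Take $d\in\cD$
with $d(n)\ge k_n$ for all these $n$. The set of type (i) given by $\eta,d$
contains every $k_n$.
\smallskip

\noindent\underline{Case 2}: otherwise.

The sets $y\cap I[R_\eta]$ are infinite, as $y$ is $\bar I$-large, and they
are $\subseteq^*$-decreasing. Let $E$ be a non-principal ultrafilter on
$\omega$ containing all of them. For each $\eta$ there is $n_\eta$ with
$c_\eta^{-1}\{n_\eta\}\in E$.

As $\{f_\eta:\eta<\mu\}$ is not measurable, there is a finite non-empty $u$
for which $s=\bigcap_{\eta\in u}f_\eta^{-1}\{n_\eta\}$ is finite. The set
$y\cap\bigcap_{\eta\in u}c_\eta^{-1}\{n_\eta\}$ belongs to $E$, so it is
infinite, whereas $y\cap\bigcup s$ is finite. So $y$ has infinite intersection
with a set of type (ii).
\end{proof}

\begin{theorem}\label{mad}
If $\gp=\gd=\mu$ and $\Ms(\nu,\mu)$ fails for every infinite $\nu<\mu$, then
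$\ga=\mu$.
\end{theorem}

\begin{proof}
As $\gb\le\ga$, it suffices to find an infinite MAD family of size at most
$\mu$.
\smallskip

\noindent\underline{Stage A}: Preparation.

Fix interval partitions $\bar I^\alpha$ for $\alpha<\mu$ such that
\begin{enumerate}
\item[$(*)_1$] every infinite $y\subseteq\omega$ is $\bar I^\alpha$-large for
all large enough $\alpha<\mu$.
\end{enumerate}
[Why? As $\gb=\gd=\mu$, there is a $\le^*$-increasing dominating sequence
$\langle g_\alpha:\alpha<\mu\rangle$. Arrange that
$\max I^\alpha_j\ge g_\alpha(\min I^\alpha_j)$. Then $y$ is
$\bar I^\alpha$-large as soon as $g_\alpha$ eventually dominates
$k\mapsto\min(y\setminus k)$.]

Let $S=\{\alpha<\mu:\cf(\alpha)=\omega\}$. For $\alpha\in S$ fix a
non-decreasing unbounded function $n_\alpha:\alpha\to\omega$. Let
$\langle(\alpha(\xi),d_\xi):\omega\le\xi<\mu\rangle$ list $S\times\cD$ so that
$\alpha(\xi)\le\xi$. To get such a list, start from one in which every pair
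occurs unboundedly often, and change $\alpha(\xi)$ to $\omega$ wherever it
exceeds $\xi$.
\smallskip

\noindent\underline{Stage B}: The construction.

We choose sets $a_\xi\subseteq\omega$ for $\xi<\mu$, possibly finite, with
pairwise finite intersections. Let $\cA_\xi$ be the family of the infinite
sets among the $a_\eta$, $\eta<\xi$. We also choose infinite sets
$R^\alpha_\xi$ for $\alpha\in S$ and $\alpha\le\xi<\mu$, which are
$\subseteq^*$-decreasing in $\xi$. They index the reserved intervals of
$\bar I^\alpha$.

Let $\langle a_n:n<\omega\rangle$ be a partition of $\omega$ into infinite
sets. For $\omega\le\xi<\mu$ we take four steps.
\smallskip

\noindent\emph{Step 1.} Apply \ref{catch} to $\cA_\xi$ and $\bar I^\xi$. List
the resulting family as $\{G_{\xi,\beta}:\beta<\mu\}$.
\smallskip

\noindent\emph{Step 2.} If $\xi\in S$, choose an infinite $R^\xi_\xi$ and
$h_\xi:I^\xi[R^\xi_\xi]\to\omega$ such that
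\begin{enumerate}
\item[$(*)_2$] if $\eta<\xi$, then $h_\xi(k)\le n_\xi(\eta)$ for almost all
$k\in a_\eta\cap\Dom(h_\xi)$;
\item[$(*)_3$] if $\omega\le\gamma<\xi$ and $\beta<\xi$, then
$h_\xi(k)\ge n_\xi(\gamma)$ for almost all
$k\in G_{\gamma,\beta}\cap\Dom(h_\xi)$.
\end{enumerate}
[Why can we? These are $|\xi|<\gp$ demands, so we need only check clause (c)
of \ref{colour}. Consider finitely many of them. If $\eta<\gamma$, then
$a_\eta\cap G_{\gamma,\beta}$ is finite. So for large $k$, whenever $k$ lies in
two of the sets under consideration, $a_\eta$ and $G_{\gamma,\beta}$, we have
$\gamma\le\eta$ and hence $n_\xi(\gamma)\le n_\xi(\eta)$. Thus no lower bound
imposed at $k$ exceeds an upper bound imposed at $k$.]

For $d\in\cD$ put
\[
H(\xi,d)=\{k\in\Dom(h_\xi):k\le d(h_\xi(k))\}.
\]
On this set $h_\xi$ is finite-to-one, so $(*)_2$ gives
\begin{enumerate}
\item[$(*)_4$] $H(\xi,d)\cap a_\eta$ is finite for all $\eta<\xi$.
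\end{enumerate}

\noindent\emph{Step 3.} If $\xi$ is a limit ordinal, then for
$\alpha\in S\cap\xi$ let $R^\alpha_\xi$ be an infinite pseudo-intersection of
$\langle R^\alpha_\eta:\alpha\le\eta<\xi\rangle$. It exists as $\xi<\gp$. If
$\xi$ is a successor, these sets were chosen in Step 4 for its predecessor.
\smallskip

\noindent\emph{Step 4.} Let $\alpha=\alpha(\xi)$. Choose an infinite
$J_\xi\subseteq R^\alpha_\xi$ such that for every $\gamma\in S\cap(\xi+1)$ the
set
\[
R^\gamma_{\xi+1}:=
\{j\in R^\gamma_\xi:I^\gamma_j\cap I^\alpha[J_\xi]=\emptyset\}
\]
is infinite.

[Why can we? For each such $\gamma$, let $r_\gamma(k)$ be so large that
$(k,r_\gamma(k))$ includes $I^\gamma_j$ for some $j\in R^\gamma_\xi$. As
$\xi<\gb$, one function $r$ eventually dominates every $r_\gamma$. Choose
$J_\xi=\{j_0<j_1<\cdots\}$ with
$\min I^\alpha_{j_{i+1}}>r(\max I^\alpha_{j_i})$ for all $i$.]

Put
\[
a_\xi=H(\alpha,d_\xi)\cap I^\alpha[J_\xi].
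\]
We check that $a_\xi\cap a_\eta$ is finite for $\eta<\xi$. For $\eta<\alpha$
this follows from $(*)_4$. For $\alpha\le\eta<\xi$, Step 4 for $\eta$ made
$a_\eta$ disjoint from $I^\alpha[R^\alpha_{\eta+1}]$, and
$J_\xi\subseteq R^\alpha_\xi\subseteq^*R^\alpha_{\eta+1}$. This completes the
induction.
\smallskip

\noindent\underline{Stage C}: $\cA_\mu$ is maximal.

Toward a contradiction, let $y\in\cA_\mu^\perp$ be infinite. By $(*)_1$ there
is $\gamma_0\ge\omega$ such that $y$ is $\bar I^\gamma$-large for all
$\gamma\ge\gamma_0$. For each such $\gamma$, Step 1 provides
$\beta(\gamma)<\mu$ such that
\[
y_\gamma:=y\cap G_{\gamma,\beta(\gamma)}
\]
is infinite. By $(*)_1$ there is $\beta'(\gamma)\in(\beta(\gamma),\mu)$ such
that $y_\gamma$ is $\bar I^\delta$-large for all $\delta\ge\beta'(\gamma)$. As
$\mu$ is regular and uncountable, there is $\alpha\in S$ above $\gamma_0$ with
$\beta'(\gamma)<\alpha$ for all $\gamma\in[\gamma_0,\alpha)$.

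For almost all $j\in R^\alpha_\alpha$ the set $y\cap I^\alpha_j$ is non-empty.
Let $k_j$ be a point of it at which $h_\alpha$ is largest. Then
\begin{enumerate}
\item[$(*)_5$] $h_\alpha(k_j)$ tends to infinity along $j\in R^\alpha_\alpha$.
\end{enumerate}
[Why? Given $m$, choose $\gamma\in[\gamma_0,\alpha)$ with
$n_\alpha(\gamma)\ge m$. The set $y_\gamma\subseteq y$ is
$\bar I^\alpha$-large. Since $\beta(\gamma)<\alpha$, by $(*)_3$ we have
$h_\alpha(k)\ge m$ for almost all $k\in y_\gamma\cap\Dom(h_\alpha)$.]

By $(*)_5$, $h_\alpha$ takes each value at only finitely many $k_j$. So there
is $d\in\cD$ with $k_j\le d(h_\alpha(k_j))$ for all these $j$, that is, every
$k_j$ lies in $H(\alpha,d)$. Take $\xi$ with
$(\alpha(\xi),d_\xi)=(\alpha,d)$. As $J_\xi\subseteq^*R^\alpha_\alpha$, we have
$k_j\in y\cap a_\xi$ for almost all $j\in J_\xi$. So $y\cap a_\xi$ is infinite.
In particular $a_\xi\in\cA_\mu$, contrary to the choice of $y$.
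\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $\ga>\mu$, then \ref{mad} gives $\nu<\mu$ with $\Ms(\nu,\mu)$. Conversely,
given such a $\nu$, Claim \ref{avg} shows $\ga\ne\mu$, while
$\ga\ge\gb=\mu$.
\end{proof}

\begin{proof}[Proof of Conclusion \ref{D}]
Part (1) follows from \ref{least}(b) and \ref{mad}. For part (2) let
$\mu=\gp=\gi$. Then $\gd=\mu$, and by \ref{avg} the property $\Ms(\nu,\mu)$
fails for all infinite $\nu\le\mu$. Now apply \ref{mad}.
\end{proof}

\section{Recovering the measurable}

We quote the following on the core model $K$ of Dodd and Jensen
\cite{DJ81}, \cite{DJ82}.

\begin{fact}\label{dj}
$K$ is an inner model of $\mathrm{ZFC}+\mathrm{GCH}$. If there is no inner
model with a measurable cardinal, then
\begin{enumerate}
\item[(a)] every uncountable set of ordinals is included in a member of $K$ of
the same cardinality;
\item[(b)] there is no non-trivial elementary embedding of $K$ into an inner
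model.
\end{enumerate}
\end{fact}

\begin{claim}\label{inner}
If $\gp=\gd<\ga$, then there is an inner model with a measurable cardinal.
\end{claim}

\begin{proof}
Suppose not, and let $\mu=\gd$. By \ref{C} there is a least $\nu$ with
$\Ms(\nu,\mu)$, and $\nu<\mu$. By \ref{least}(b) we have $\nu>\omega_2$; here
$\omega_2$ is always computed in $\bV$. Since $K$ satisfies GCH, it contains at
most $\nu^+\le\mu$ functions from $\nu$ to $\omega_2$. By \ref{least}(a), all
of them are constant modulo some non-principal ultrafilter $D$ on $\nu$. Now
\begin{enumerate}
\item[$\boxtimes$] if $X_n\in D\cap K$ for $n<\omega$, then
$\bigcap_nX_n\ne\emptyset$.
\end{enumerate}
[Why? Apply \ref{dj}(a) through an enumeration of $\cP(\nu)\cap K$ lying in
$K$. We get $\cY\in K$ with
$\{X_n:n<\omega\}\subseteq\cY\subseteq\cP(\nu)$ and $|\cY|\le\aleph_1$. So
$|\cY|^K<\omega_2$, and by GCH in $K$ there is in $K$ an injection of
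$\cP(\cY)\cap K$ into $\omega_2$. Therefore the function
$\eta\mapsto\{Y\in\cY:\eta\in Y\}$, which lies in $K$, is constant on some
$W\in D$. Each $X_n$ meets $W$, and hence includes it.]

Form the ultrapower of $K$ by $D$, using only functions from $K$. \L o\'s's
theorem holds for it, and by $\boxtimes$ it is well founded. So we obtain an
elementary embedding of $K$ into an inner model. As $D$ is non-principal, the
ordinal represented by the identity function is not in its range. This
contradicts \ref{dj}(b).
\end{proof}

\begin{claim}\label{ground}
Assume $2^{<\mu}=\mu$, and that the c.c.c.\ forcing $\bbP$ forces
$\gp=\gd=\mu<\ga$. Then some $\kappa<\mu$ is quasi-measurable.
\end{claim}

\begin{proof}
By \ref{C} there are $p\in\bbP$ and $\nu<\mu$ with $p\Vdash\Ms(\nu,\mu)$. As
$2^\nu\le\mu$, there is a name $\dot D$ which $p$ forces to be a non-principal
ultrafilter on $\nu$ modulo which all members of $({}^\nu\omega)^{\bV}$ are
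constant. In $\bV$ put
\[
I=\{X\subseteq\nu:p\Vdash X\notin\dot D\}.
\]
This is a proper ideal containing the singletons.

To see that it is a $\sigma$-ideal, let $X_n\in I$ for $n<\omega$. Let
$f(\eta)=1+\min\{n:\eta\in X_n\}$ on $\bigcup_nX_n$, and $f(\eta)=0$ elsewhere.
Then $p$ forces the constant value of $f$ modulo $\dot D$ to be $0$, so
$\bigcup_nX_n\in I$.

For $X\notin I$ pick an extension $p_X$ of $p$ forcing $X\in\dot D$. If
$X\cap Y\in I$, then $p_X$ and $p_Y$ are incompatible. So $\cP(\nu)/I$ is
c.c.c.

Let $\kappa$ be the least size of a subfamily of $I$ whose union is not in
$I$, so $\omega<\kappa\le\nu$. Take such a subfamily $\{Y_i:i<\kappa\}$
consisting of pairwise disjoint sets. The ideal
$\{Z\subseteq\kappa:\bigcup_{i\in Z}Y_i\in I\}$ witnesses that $\kappa$ is
quasi-measurable.
\end{proof}

\section{On $\mathrm{CON}(\gp=\gu=\gd<\ga)$}

\begin{theorem}\label{force}
Assume
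\begin{enumerate}
\item[(a)] $\kappa$ is quasi-measurable;
\item[(b)] $\mu,\lambda$ are regular, $\kappa<\mu<\lambda$ and
$\lambda^\kappa=\lambda$.
\end{enumerate}
Then some c.c.c.\ forcing forces
\[
\add(\cN)=\gs=\gu=\cof(\cN)=\mu\quad\text{and}\quad\ga=\gi=\gc=\lambda.
\]
If $\lambda^{<\mu}=\lambda$, it can be chosen to force $\gp=\mu$ as well.
\end{theorem}

The proof takes up the rest of the section. We first collect the standard
material which it uses.

Fix an ideal $I$ witnessing (a), and let $\bbB$ be the forcing given by
$\cP(\kappa)/I$. If $H\subseteq\bbB$ is generic, the generic ultrapower of
$\bV$ is well founded. It gives an elementary $\bj:\bV\to M$ with critical
point $\kappa$, and $M$ is closed under $\kappa$-sequences in $\bV[H]$
\cite[Chapter 22]{Je03}.

For a non-principal ultrafilter $U$ on $\omega$, let $\bbL(U)$ be Laver forcing
with $U$. Its conditions are the trees of finite increasing sequences which
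have a stem, and in which each node extending the stem has a set of immediate
successors belonging to $U$. It is $\sigma$-centered, and the range of its
generic real is almost contained in each member of $U$.

Let $\LOC$ be localization forcing. It is a $\sigma$-linked Suslin forcing,
and it makes the union of all Borel null sets coded in the ground model null
\cite{BJ95}.

\begin{definition}
A \emph{tag} on a forcing $\bbQ$ is a map $\tau$ which assigns to each
condition a finite partial function from the ordinals to $\omega$, such that
$p,q$ are compatible whenever $\tau(p)\cup\tau(q)$ is a function.
\end{definition}

Tags are taken from \cite[\S4]{Sh21}. By the $\Delta$-system lemma, a forcing
with a tag is c.c.c. A $\sigma$-linked forcing has a tag whose values have
domain $\{0\}$.

\begin{definition}\label{K}
1) $\gK$ is the class of FS iterations
$\bq=\langle\bbP_\alpha,\dot\bbQ_\alpha:\alpha<\mu\rangle$, with limit
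$\bbP_\mu$, together with names $\dot U_\alpha,\dot\tau_\delta$, such that the
following is forced:
\begin{enumerate}
\item[(a)] $\bbQ_0$ is c.c.c.;
\item[(b)] for odd $\alpha$, $\dot\bbQ_\alpha=\bbL(\dot U_\alpha)$, with
generic real $\dot\ell_\alpha$, and $\Rang(\dot\ell_\beta)\in\dot U_\alpha$ for
all odd $\beta<\alpha$;
\item[(c)] for even successor $\alpha$, $\dot\bbQ_\alpha=\LOC$;
\item[(d)] for limit $\delta>0$, $\dot\tau_\delta$ is a tag on
$\dot\bbQ_\delta$;
\item[(e)] each $\dot\bbQ_\alpha$ has size at most $\lambda$.
\end{enumerate}

\noindent
2) $\bq\le\bq'$ means that for each $\alpha<\mu$ we have
$\bbP_\alpha\lessdot\bbP'_\alpha$, and $\bbP'_\alpha$ forces:
\begin{enumerate}
\item[(f)] $\dot\bbQ_\alpha$ is a suborder of $\dot\bbQ'_\alpha$ with the same
incompatibility relation, and every maximal antichain of $\dot\bbQ_\alpha$
lying in $\bV^{\bbP_\alpha}$ is maximal in $\dot\bbQ'_\alpha$;
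\item[(g)] $\dot U_\alpha\subseteq\dot U'_\alpha$ and
$\dot\tau_\alpha\subseteq\dot\tau'_\alpha$, where these are defined.
\end{enumerate}
\end{definition}

For $\bq\in\gK$ and $\alpha\le\mu$, the forcing $\bbP_\alpha$ is c.c.c.\ and
has a dense subset of size at most $\lambda=\lambda^{\aleph_0}$. So (e) is
automatic at successor coordinates. We use the standard fact that if (f) holds
at all $\alpha<\beta$, then $\bbP_\beta\lessdot\bbP'_\beta$; see \cite{BF11}.

The class $\gK$ is not empty. Take trivial forcings at $0$ and at limit
coordinates. The ranges of the Laver reals are then $\subseteq^*$-decreasing by
induction, so $\dot U_\alpha$ can always be chosen.

\begin{subc}\label{succ}
Let $\alpha$ be a successor and $\bbP_\alpha\lessdot\bbP'_\alpha$. For iterands
as in {\rm\ref{K}(b),(c)}, clause {\rm(g)} at $\alpha$ implies clause {\rm(f)}
at $\alpha$.
\end{subc}

\begin{proof}
For $\LOC$, maximality of a countable antichain is a $\Pi^1_1$ statement, so
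it is absolute.

Two Laver trees are compatible exactly when they share a node extending both
stems, and this is absolute. Let $A$ be a maximal antichain of $\bbL(U)$ in the
smaller model. There, give a finite increasing sequence $t$ rank $0$ if it
belongs to some $T\in A$ and extends the stem of $T$. Give it rank at most
$\xi$ if $t^\frown\langle n\rangle$ has rank below $\xi$ for a set of $n$ in
$U$.

Every $t$ has a rank. Otherwise the unranked nodes would provide a condition
with stem $t$ incompatible with every member of $A$. Now let
$T'\in\bbL(U')$, where $U'\supseteq U$. Starting from its stem, we can lower
the rank inside $T'$ until it is $0$. So $T'$ is compatible with a member of
$A$.
\end{proof}

\begin{subc}\label{ub}
Let $\langle\bq^\zeta:\zeta<\varepsilon\rangle$ be increasing in $\gK$, where
$0<\varepsilon\le\lambda$, and let
$\langle\bbQ^\zeta_0:\zeta<\varepsilon\rangle$ be continuous.

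\noindent
1) There is an upper bound $\bq\in\gK$ with
$\dot\bbQ_\alpha=\bigcup_\zeta\dot\bbQ^\zeta_\alpha$ for $\alpha=0$ and for
limit $\alpha$.

\noindent
2) If $\cf(\varepsilon)>\omega$, then $\bigcup_\zeta\bbP^\zeta_\mu$ is dense in
the resulting $\bbP_\mu$.

\noindent
3) Let $\bq\in\gK$, let $0<\delta<\mu$ be a limit ordinal, and let $\dot\bbR$
be a $\bbP_\delta$-name for a $\sigma$-centered forcing of size at most
$\lambda$. Then some $\bq'\ge\bq$ has $\bbQ'_0=\bbQ_0$ and
$\dot\bbQ'_\delta=\dot\bbQ_\delta\times\dot\bbR$.
\end{subc}

\begin{proof}
1) We define the iterands by induction on $\alpha$. At $0$, the union of a
continuous $\lessdot$-increasing chain of c.c.c.\ forcings is c.c.c., and each
member of the chain is a complete subforcing of it.

At odd $\alpha$, extend $\bigcup_\zeta\dot U^\zeta_\alpha$ to an ultrafilter in
$\bV^{\bbP_\alpha}$. The earlier Laver reals are those of $\bq^0$, so (b)
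holds. At even successors take $\LOC$. In both cases \ref{succ} applies.

At limit $\alpha>0$, take the union of the iterands and the union of the tags.
The latter is a tag, and the union preserves order and incompatibility. Let
$A\in\bV^{\bbP^\zeta_\alpha}$ be a maximal antichain of $\bbQ^\zeta_\alpha$. Any
condition of the union lies in $\bbQ^\xi_\alpha$ for some $\xi\ge\zeta$, and
there it is compatible with a member of $A$. So (f) holds.

2) We show by induction on $\alpha\le\mu$ that $\bigcup_\zeta\bbP^\zeta_\alpha$
is dense in $\bbP_\alpha$. Limit steps are immediate. Given the statement for
$\alpha$, by the c.c.c.\ each real of $\bV^{\bbP_\alpha}$ lies in some
$\bV^{\bbP^\zeta_\alpha}$. Conditions at successor coordinates are coded by
reals, and $U_\alpha\cap\bV^{\bbP^\zeta_\alpha}=U^\zeta_\alpha$ for odd
$\alpha$. Hence in all cases
$\dot\bbQ_\alpha=\bigcup_\zeta\dot\bbQ^\zeta_\alpha$ is forced, and the
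statement for $\alpha+1$ follows.

3) Proceed as in (1) for the chain whose only member is $\bq$, but use the
product at $\delta$, identifying $q$ with $(q,1)$. Let $i$ be an ordinal not
used by $\tau_\delta$. For $r\ne1$ give $(q,r)$ the tag
$\tau_\delta(q)\cup\{(i,n)\}$, where $n$ is the index of a centered piece
containing $r$.
\end{proof}

\begin{subc}\label{ult}
For every $\bq\in\gK$ there is $\bq'\ge\bq$ in $\gK$ such that $\bbP'_\mu$
forces ${}^\kappa\omega\cap\bV^{\bbP_\mu}$ to be measurable in the sense of
\ref{ms}.
\end{subc}

\begin{proof}
Let $H\subseteq\bbB$ be generic, with $\bj:\bV\to M$ as above. Write
$\bj(\bq)=\langle\bbP^*_\beta,\dot\bbQ^*_\beta:\beta<\bj(\mu)\rangle$.

As $M$ is closed under $\omega_1$-sequences in $\bV[H]$, each $\bbP^*_\beta$ is
c.c.c.\ in $\bV[H]$, and its nice names for reals all lie in $M$. So the
corresponding extensions of $M$ and of $\bV[H]$ have the same reals. Therefore
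$\bj(\bq)$ can be regarded as an FS iteration in $\bV[H]$, of length
$\bj(\mu)$, satisfying \ref{K}(a)--(d). It satisfies (e) too, since
$|\bj(\lambda)|\le(\lambda^\kappa)^{\bV}=\lambda$.
\smallskip

\noindent\underline{Defining $\bq'$}:
For $\alpha\le\mu$ let $\alpha^*=\sup\{\bj(\beta)+1:\beta<\alpha\}$. This is a
continuous increasing function of $\alpha$. We have $\alpha^*=\bj(\alpha)$ if
$\alpha$ is $0$ or a successor. Also $\mu^*=\bj(\mu)$, as $\mu$ is regular and
above $\kappa$.

Group the coordinates of $\bj(\bq)$ into the segments $[\alpha^*,\bj(\alpha)]$
for $\alpha<\mu$, and attach $\bbB$ to the first one. This gives an FS
iteration $\bq'$ of length $\mu$ in $\bV$, whose limit is equivalent to
$\bbB*\bj(\bbP_\mu)$. Its first iterand is $\bbB*\bj(\bbQ_0)$, which is c.c.c.
At a successor $\alpha$ its iterand is $\dot\bbQ^*_{\bj(\alpha)}$, so (b) and
(c) hold.

At a limit $\delta>0$, the iterand $\bbQ'_\delta$ is an FS iteration along
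$[\delta^*,\bj(\delta)]$ of forcings with tags. Restrict it to the dense set of
conditions $x$ such that $x\restriction\beta$ decides the tag of $x(\beta)$,
say as $t^x_\beta$, for each $\beta\in\Dom(x)$. Put
\[
\tau'_\delta(x)=\{((\beta,i),n):\beta\in\Dom(x),\ (i,n)\in t^x_\beta\}.
\]
If $\tau'_\delta(x)\cup\tau'_\delta(y)$ is a function, we can build a common
extension of $x,y$ coordinate by coordinate. So $\tau'_\delta$ is a tag, once
the pairs $(\beta,i)$ are coded by ordinals.
\smallskip

\noindent\underline{Embedding $\bq$}:
The map $\bj$ sends $\bbP_\alpha$ into $\bbP^*_{\alpha^*}$, because supports
are finite. A maximal antichain $A\in\bV$ of $\bbP_\alpha$ is countable, so
$\bj(A)=\bj[A]$. Hence a generic $G^*_{\alpha^*}\subseteq\bbP^*_{\alpha^*}$
yields the filter $G_\alpha=\bj^{-1}[G^*_{\alpha^*}]$, which is
$\bbP_\alpha$-generic over $\bV$. However $G^*_{\alpha^*}$ is continued to a
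generic $G^*_{\bj(\alpha)}$, the map $\bj$ lifts to an elementary embedding
\[
\bj:\bV[G_\alpha]\to M[G^*_{\bj(\alpha)}].
\]

At $0$, identify $q$ with $(1,\bj(q))$; this embedding is complete by the
remark on antichains. At successors the lifted map fixes every real. So (g)
holds, and (f) follows from \ref{succ}.

At a limit $\delta>0$, identify $q\in\bbQ_\delta$ with the condition whose only
coordinate is $\bj(\delta)$ and whose value there is a name for $\bj(q)$. By
elementarity this preserves order and incompatibility. A maximal antichain
$A\in\bV[G_\delta]$ of $\bbQ_\delta$ is countable, so $\bj[A]=\bj(A)$ is forced
to be maximal in the last iterand of the segment. Thus (f) holds. The tag of
the condition identified with $q$ is
\[
\{((\bj(\delta),\bj(i)),n):(i,n)\in\tau_\delta(q)\}.
\]
Choose the injective coding of pairs so that $(\bj(\delta),\bj(i))$ gets the
code $i$ for each $i$ used by $\tau_\delta$. Then (g) holds.

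At $0$ and at limit coordinates, pass to dense subsets of size at most
$\lambda$ which include the old iterands. This is possible as
$\lambda^\kappa=\lambda$. Now $\bq\le\bq'\in\gK$.
\smallskip

\noindent\underline{Measuring}:
In the extension by $\bbP'_\mu$ we have the lifted embedding
$\bj:\bV[G_\mu]\to M[G^*_{\bj(\mu)}]$. For $f:\kappa\to\omega$ in $\bV[G_\mu]$
let $n_f=\bj(f)(\kappa)$. If $X$ is an intersection of finitely many sets
$f^{-1}\{n_f\}$, then $\kappa\in\bj(X)$. So $X$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{force}]
Choose an increasing sequence $\langle\bq^\zeta:\zeta\le\lambda\rangle$ in
$\gK$, using \ref{ub}(1) at limits and \ref{ult} at successors.

If $\lambda^{<\mu}=\lambda$, we also apply \ref{ub}(3) once in each successor
step, as follows. For each $\zeta$ there are, up to equivalence, at most
$\lambda$ many $\bbP^\zeta_\mu$-names for sequences, of a fixed length below
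$\mu$, of subsets of $\omega$ with all finite intersections infinite. Each of
them is equivalent to a $\bbP^\zeta_\delta$-name for some limit
$0<\delta<\mu$. By bookkeeping, we treat each of them at some later step. For
$\dot\bbR$ we take the usual $\sigma$-centered forcing of size $<\mu$ which
adds an infinite pseudo-intersection.

Let $\bbP=\bbP^\lambda_\mu$, and work in $\bV^{\bbP}$. As $\bbP$ is c.c.c.\ and
has a dense subset of size at most $\lambda$, we have $\gc\le\lambda$. Any
fewer than $\mu$ reals lie in $\bV^{\bbP^\lambda_\alpha}$ for some
$\alpha<\mu$. By \ref{ub}(2) and the regularity of $\lambda$, any sequence of
fewer than $\lambda$ reals, or of functions from $\kappa$ to $\omega$, lies in
$\bV^{\bbP^\zeta_\mu}$ for some $\zeta<\lambda$.
\begin{enumerate}
\item[$\boxtimes_1$] $\add(\cN)=\cof(\cN)=\mu$, and hence $\gb=\gd=\mu$.
\end{enumerate}
[Why? Each $\LOC$ coordinate gives a null set including all Borel null sets
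coded before it. So the union of any fewer than $\mu$ null sets is included in
one of these $\mu$ sets.]
\begin{enumerate}
\item[$\boxtimes_2$] $\gs=\gu=\mu$.
\end{enumerate}
[Why? The sets $\Rang(\ell_\alpha)$ are $\subseteq^*$-decreasing, and no set in
$\bV^{\bbP^\lambda_\alpha}$ splits $\Rang(\ell_\alpha)$. So $\gs\ge\mu$, and
together with the cofinite sets they generate an ultrafilter. Now use
$\gs\le\gd$ and $\gb\le\gu$.]
\begin{enumerate}
\item[$\boxtimes_3$] $\ga=\gi=\gc=\lambda$.
\end{enumerate}
[Why? Measurability of a family is upward absolute. So by \ref{ult} we have
$\Ms(\kappa,\theta)$ for every infinite $\theta<\lambda$. As
$\ga,\gi\ge\mu>\kappa$, Claim \ref{avg} gives $\ga,\gi\ge\lambda$.]

Lastly, if $\lambda^{<\mu}=\lambda$, the bookkeeping gives $\gp\ge\mu$, and
$\gp\le\gb=\mu$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
In \ref{A}, clause (A) implies (B) by \ref{force}, and (B) plainly implies (C).
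Clause (C) implies (A) by \ref{ground}.

The first assertion of \ref{B} is \ref{inner}. For the other direction of the
equiconsistency, apply \ref{force} to a measurable $\kappa$ with
$\mu=\kappa^+$ and $\lambda=(2^\kappa)^+$.
\end{proof}

\begin{discussion}
The extra assumption $\lambda^{<\mu}=\lambda$ in \ref{force} cannot be dropped.
If $\gp=\mu$, then $2^\nu=\gc$ for all infinite $\nu<\mu$. So a c.c.c.\
extension with $\gp=\mu$ and $\gc=\lambda$ satisfies $\lambda^{<\mu}=\lambda$,
and then so does the ground model.
\end{discussion}

\begin{thebibliography}{GK21}

\bibitem[BJ95]{BJ95} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the
Structure of the Real Line}, A K Peters, 1995.

\bibitem[Bl10]{Bl10} A. Blass, \emph{Combinatorial cardinal characteristics of
the continuum}, Handbook of Set Theory, Springer, 2010, 395--489.

\bibitem[Br07]{Br07} J. Brendle, \emph{Mad families and ultrafilters}, Acta
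Univ. Carolin. Math. Phys. 48 (2007).

\bibitem[BF11]{BF11} J. Brendle and V. Fischer, \emph{Mad families, splitting
families and large continuum}, J. Symbolic Logic 76 (2011), 198--208.

\bibitem[DJ81]{DJ81} A. Dodd and R. Jensen, \emph{The core model}, Ann. Math.
Logic 20 (1981), 43--75.

\bibitem[DJ82]{DJ82} A. Dodd and R. Jensen, \emph{The covering lemma for $K$},
Ann. Math. Logic 22 (1982), 1--30.

\bibitem[FM17]{FM17} V. Fischer and D. A. Mej\'ia, \emph{Splitting, bounding,
and almost disjointness can be quite different}, Canad. J. Math. 69 (2017);
arXiv:1508.01068.

\bibitem[GK21]{GK21} O. Guzm\'an and D. Kalajdzievski, \emph{The ultrafilter
and almost disjointness numbers}, Adv. Math. 386 (2021); arXiv:2012.02306.

\bibitem[Je03]{Je03} T. Jech, \emph{Set Theory}, third millennium edition,
Springer, 2003.

\bibitem[Me15]{Me15} D. A. Mej\'ia, \emph{Template iterations with
non-definable ccc forcing notions}, Ann. Pure Appl. Logic 166 (2015);
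arXiv:1305.4740.

\bibitem[Mr66]{Mr66} S. Mr\'owka, \emph{On $E$-compact spaces II}, Bull. Acad.
Polon. Sci. 14 (1966).

\bibitem[My64]{My64} J. Mycielski, \emph{$\alpha$-incompactness of
$N^\alpha$}, Bull. Acad. Polon. Sci. 12 (1964).

\bibitem[PG26]{PG26} J. de J. Pelayo-G\'omez, \emph{$\gd=\omega_1$ implies
$\ga=\omega_1$}, arXiv:2610.00639 (2026).

\bibitem[Sh04]{Sh04} S. Shelah, \emph{Two cardinal invariants of the continuum
$(\gd<\ga)$ and FS linearly ordered iterated forcing}, Acta Math. 192 (2004),
187--223.

\bibitem[Sh21]{Sh21} S. Shelah, \emph{Are $\ga$ and $\gd$ your cup of tea?
Revisited}, arXiv:2108.03666 (2021).

\bibitem[Va90]{Va90} J. E. Vaughan, \emph{Small uncountable cardinals and
topology}, with an appendix by S. Shelah, Open Problems in Topology,
North-Holland, 1990.

\end{thebibliography}

\end{document}
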